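# A mixed moment of sextic character sums and the zero-free half-plane Re s > 76/87

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every finite-order Hecke $L$-function over $\mathbb Q(\sqrt{-3})$ is zero-free for $\operatorname{Re}s>76/87=0.873563\ldots$. The best earlier boundary known to us is $0.874462\ldots$. We use OpenAI's cubic theta construction. The new ingredient is a bound for the second moment of central values of sextic $L$-functions, weighted by a smooth character sum and a product of prime sums.

## 1. Introduction

Let $F=\mathbb Q(\sqrt{-3})$, and let $\beta_*$ be the supremum of the real parts of the zeros of all finite-order Hecke $L$-functions over $F$. The following upper bounds have been obtained.

| Bound for $\beta_*$ | Source |
|---|---|
| $7/8=0.875$ | OpenAI [O] |
| $0.874957019\ldots$ | Liu [L1] |
| $0.8748867$ | Xu and Sang [XS] |
| $0.874886647\ldots$ | Liu [L2] |
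| $0.874468307\ldots$ | later work of Liu, as reported in [CW] |
| $0.874462057\ldots$ | Chang and Wang [CW] |

The last three are stated over all number fields. We treat only $F$.

**Theorem 1.** *We have*
$$\beta_*\le \frac{76}{87}=\frac78-\frac1{696}=0.873563\ldots .$$
*Thus no finite-order Hecke $L$-function over $F$, and no Dirichlet $L$-function, vanishes in $\operatorname{Re}s>76/87$.*

The gain over $7/8$ is about $2.7$ times that of [CW]. Like its predecessors, Theorem 1 rests on results of the preprint [O]. We quote what we need as (Q1)–(Q4) in §2 and (Q5) in §6, in the form recorded in [L1] and [XS], and do not reprove these.

According to [R, §5.4], on 20 November 2026 Alpöge announced a proposed proof of the Riemann hypothesis that also covers Dirichlet $L$-functions, and formal checks followed. We have not seen that work and do not use it. If correct, it supersedes the Dirichlet case of Theorem 1. Our claim of novelty concerns the full Hecke family, whose members are in general not products of Dirichlet $L$-functions.

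### What is new

Let $\psi_u$ be the sextic character attached to $u$. Let $S_u(m)$ be a normalized smooth sum of $\psi_u$ of length $U^m$, and let $Q_u$ be a normalized product of sufficiently short prime sums, of total length $U^z$. Theorem 2 in §4 gives, on omitting a sparse set of degenerate $u$,
$$\sum_{\mathrm Nu\le U}|L(\tfrac12,\psi_u)\,S_u(m)\,Q_u|^2\ll U^{1+\varepsilon}\qquad\text{if}\quad z\le\min\{m,\tfrac7{18}(1-2m)\}.\tag{1.1}$$

For this moment, [O, Lemma 18.1] allows $z\le\frac19(1-2m)$. If the central value is replaced by a second copy of $S_u(m)$, that lemma allows $\frac29(1-2m)$. Liu's later work raises this to $\frac{19}{54}(1-2m)$, and [CW] adds about $1/1000$ for $0.41\le m\le0.43$. We use (1.1) both to count characters having a zero far to the right and to bound their central values.

We prove (1.1) by iterating Proposition 3.3, an inequality for arbitrary coefficients. It removes one prime sum of length $P$ and divides the range of $u$ by $P^6$. The functional equation shortens the central value at every step.

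Several ideas come from elsewhere.

- Double Poisson summation, and subtracting a second product of the same total length, come from [O, §18]. The recursion is in the tradition of Heath-Brown [HB] and X. Li [Li].
- Judging from [CW, §4], the trade of $P$ against $P^6$ is already made, once, there and in Liu's later work.
- Averaging the numerator $L$-function over each class of characters is due to Xu and Sang [XS].

## 2. Preliminaries

### Arithmetic

Write $q_a=|a|^2$ for the norm. Fix a primitive finite-order Hecke character $\eta$ and the ray class group $\mathcal T$ of [L1, §4.3], with modulus divisible by $12$. Let $\Theta$ be the finite group generated by $\eta$ and the characters of $\mathcal T$. Let $\mathcal S$ be a finite set of primes containing those dividing their moduli. Implied constants may depend on these data.

Ideals prime to $\mathcal S$ are identified with their generators $\equiv1\pmod 3$. All ideal sums, including the series $L(s,\psi)$, run over such ideals, and $p$ is always prime. The letters $u,v$ denote arbitrary nonzero integers of $F$. The symbol $\sum^{(6)}$ restricts $u$ to be sixth-power-free and prime to $\mathcal S$.

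Put $\chi_n(u)=(u/n)_6$, which is zero unless $(u,n)=1$, and put $\psi_u(n)=\chi_n(u)$. This is a finite-order Hecke character with a modulus of norm $O(q_u)$. Call $u$ *exceptional* if $6\mid \operatorname{ord}_p u$ for all $p\notin\mathcal S$, and *regular* otherwise. There are $O(K^{1/6})$ exceptional $u$ with $q_u\le K$, and for them $\psi_u$ has bounded conductor. For regular $u$, every $\nu\psi_u$ with $\nu\in\Theta$ is nonprincipal.

Sextic reciprocity reads $\chi_m(n)=\mathcal R(n,m)\chi_n(m)$, where $\mathcal R$ is a $\pm1$-valued bicharacter modulo $4$ [L1, §2]. For squarefree $n$, let $\gamma(n)$ be the normalized Gauss sum of $\chi_n$. Then $|\gamma(n)|=1$ and
$$\gamma(mn)=\gamma(m)\gamma(n)\mathcal R(n,m)\chi_n(m)^2\qquad((m,n)=1).\tag{2.1}$$

### Conventions

A parameter $Z$ tends to infinity, and all lengths are $Z^{O(1)}$. We write $A\lessapprox B$ for $|A|\le Z^{o(1)}B$. *Negligible* means $O(Z^{-A})$ for every $A$. Integrals against rapidly decreasing kernels can be truncated at a height $Z^{o(1)}$ with negligible error.

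A *twist* is a function $\theta(n)=\nu(n)q_n^{it}$ with $\nu\in\Theta$ and $|t|\le T$, where $1\le T=Z^{o(1)}$. A *weight* is a fixed $W\in C_c^\infty(0,\infty)$. Fix a weight $\Omega$ supported in $[\frac12,2]$ with $\sum_{j\in\mathbb Z}\Omega(2^jx)=1$. Put
$$S(\psi;X)=X^{-1/2}\sum_n\psi(n)W(q_n/X).$$
Define $M(\psi;X)$ by inserting $\mu(n)$, and $Q(\psi;X)$ by restricting $n$ to primes. Taking suprema over twists and over a finite set of weights, put
$$\mathsf L(u)=1+\sup|L(\tfrac12,\theta\psi_u)|,\qquad \mathsf S(u;X)=1+\sup_{X'\le TX}|S(\theta\psi_u;X')|,$$
$$\mathsf M(u;X)=\sup|M(\theta\psi_u;X)|,\qquad \mathsf Q(u)=1+\sup|Q(\theta\psi_u;P)|.$$
In §§2–4, upper bounds for such suprema are asserted for every $T=Z^{o(1)}$ and every finite set of weights. When a supremum occurs on the right of an inequality, $T$ and the set of weights may be enlarged.

In a mean square over $u$, we may assume that twists, weights and lengths do not depend on $u$. To see this, apply $\sup|g|^2\ll\int(|g|^2+|g'|^2)$ in the variables $t$ and $\log X'$ to $X'^{-it}S$, and similarly for $M$ and $Q$. Differentiation only changes the weight, without enlarging its support. We call this *freezing*. The constant $1$ is itself a sum $S$ of length $1$.

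### Quoted estimates

The moments below are stated in [L1, §9] and [XS, §2] for frozen sums, with polynomial dependence on the heights. Freezing gives the following forms. In (Q3) and (Q4) we take $U\ge Z^{1/10}$.

**(Q1)** [O, Theorem 1.1]. $\beta_*\le7/8$.

**(Q2)** [O, Lemma 18.1, without prime factors]. For all $K,X$,
$$\sum_{q_u\le K,\ u\text{ regular}}\mathsf S(u;X)^4\lessapprox K.$$

**(Q3)** [O, Lemma 17.6]. $\sum^{(6)}_{q_u\asymp U}\mathsf M(u;X)^2\lessapprox U+U^{1/6}X^{5/6}$.

**(Q4)** [O, Lemma 17.1]. Let $\mathsf Q_1,\dots,\mathsf Q_j$ be formed with weights supported in pairwise disjoint intervals, and write $P^j=U^z$. If $r+2z\le1-c$ and $2r+8z\le3-c$ for a fixed $c>0$, then
$$\sum_{q_u\ll U}\mathsf M(u;U^r)^2\prod_{i\le j}\mathsf Q_i(u)^2\lessapprox U.$$

### Standard bounds

Let $u$ be regular with $q_u\le K$. Put $\psi=\nu\psi_u$ and $\epsilon_Z=(\log\log Z)^{-1/2}$. Suppose $L(s,\psi)\ne0$ for $\operatorname{Re}s>\sigma\ge\frac12$ and $|\operatorname{Im}s|\le H+2$, where $H\le Z$. The Borel–Carathéodory and three-circles theorems, as in [T, §14.2], give
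$$\log L(s,\psi)=o(\log Z)\qquad(\operatorname{Re}s\ge\sigma+\epsilon_Z,\ |\operatorname{Im}s|\le H).\tag{2.2}$$

The functional equation has the form
$$L(s,\psi)=\mathcal X(s)L(1-s,\bar\psi),\qquad \mathcal X(\sigma+it)\lessapprox\big(K(1+|t|)^2\big)^{1/2-\sigma}\tag{2.3}$$
for bounded $\sigma\le\frac12$, and $\mathcal X$ is holomorphic there. Indeed, each omitted Euler factor contributes $O(q_p^{1/2-\sigma})$ to $\mathcal X$, and the conductor times the product of the omitted primes has norm $O(K)$.

**Lemma 2.1.** *For regular $u$ with $q_u\le K$:*

(a) $\mathsf Q(u)^2\lessapprox P^{3/4}$;

(b) $S(\theta\psi_u;Y)\lessapprox\mathsf S(u;K/Y)$;

(c) $\mathsf S(u;X)\lessapprox\mathsf L(u)\lessapprox\mathsf S(u;K^{1/2})$ *for every $X$.*

*Proof.* For $\operatorname{Re}s\ge0.51$, the series $\sum_p\psi(p)q_p^{-s}$ differs from $\log L(s,\psi)$ by a bounded holomorphic function. So (a) follows from Mellin inversion, (Q1) and (2.2).

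Next write
$$S(\psi;Y)=\frac1{2\pi i}\int\widehat W(s)Y^{s-1/2}L(s,\psi)\,ds.$$
The line $\operatorname{Re}s=\frac12$ gives the first half of (c).

For (b), move to $\operatorname{Re}s=-1$, apply (2.3), and split the dual series into dyadic blocks using $\Omega$. Blocks longer than $Z^{\varepsilon}K/Y$ are negligible, on moving far to the left. For the others, return to $\operatorname{Re}s=\frac12$ and conjugate.

Finally, split $L(\frac12,\theta\psi_u)$ into smooth dyadic blocks. Those longer than $ZK$ are negligible. Applying (b) to the remaining blocks longer than $K^{1/2}$ proves the second half of (c). ∎

## 3. Removing one prime sum

In this section coefficients have size $Z^{O(1)}$, $\|\cdot\|$ is the $\ell^2$ norm, and negligible errors are omitted.

**Lemma 3.1.** *If $\alpha$ is supported on squarefree $n$ with $q_n\asymp N$, then*
$$\sum_{q_u\le K}\Big|\sum_n\alpha(n)\chi_n(u)\Big|^2\ll K\|\alpha\|^2+\sum_{g,d}\sum_{e\mid g}\frac{Kq_g}{Nq_e}\sup_\theta\sum_{q_v\ll \frac{N^2q_e}{Kq_g^2}}\Big|\sum_n\alpha(gdn)\theta(n)\gamma(n)\chi_n(ed^2)\overline{\chi_n(v)}\Big|^2 .$$

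*Proof.* Majorize the range of $u$ by $w(u/\sqrt K)$, where $w\ge0$ is a radial Schwartz function whose Fourier transform $\tilde w(|\cdot|^2)$ has compact support. Expand the square, and write the two indices as $gn_1,gn_2$ with $(n_1,n_2)=1$. The character $\phi=\chi_{n_1}\bar\chi_{n_2}$ is primitive modulo $n_1n_2$.

Detect $(u,g)=1$ by Möbius inversion and apply Poisson summation. The sum over $u$ becomes
$$\sum_{e\mid g}\frac{\mu(e)\phi(e)K}{q_e\sqrt{q_{n_1n_2}}}\,\mathcal R(n_2,n_1)\chi_{n_2}(-1)\gamma(n_1)\overline{\gamma(n_2)}\sum_{v}\bar\phi(v)\,\tilde w\Big(\frac{Kq_v}{q_eq_{n_1n_2}}\Big),$$
where for the moment $v=0$ is included. That frequency occurs only when $n_1=n_2=1$, and it contributes $O(K\|\alpha\|^2)$ in total.

For $v\neq0$ we have $q_{n_i}\asymp N/q_g$, which gives the stated range of $v$ and the stated prefactor. We separate $n_1$ from $n_2$ in three steps.

1. Detect $(n_1,n_2)=1$ by $\sum_{d\mid n_1,\,d\mid n_2}\mu(d)$.
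2. Expand $\mathcal R(n_2,n_1)\chi_{n_2}(-1)$ in ray class characters modulo $12$.
3. Apply Mellin inversion to the smooth function of $q_{n_1n_2}$. Its transform decays rapidly, uniformly in $g,e,v$.

Now use $|AB|\le|A|^2+|B|^2$, write $n_i=dn$, and apply (2.1). The character $\mathcal R(\cdot,d)$ is absorbed in $\theta$. ∎

**Lemma 3.2.** *Let $\beta$ be supported on squarefree $n$ with $q_n\asymp N$. Suppose that $|\sum_n\beta(mn)\theta(n)\chi_n(u)|\le q_m^{-1/2}\Psi(u)$ for all $m,\theta,u$. Then*
$$\sum_{q_v\le K}\Big|\sum_n\beta(n)\gamma(n)\overline{\chi_n(v)}\Big|^2\lessapprox K\|\beta\|^2+\frac KN\sum_{q_u\ll N^2/K}\Psi(u)^2 .$$

*Proof.* Apply Lemma 3.1 to $\alpha=\overline{\beta\gamma}$, calling the new frequency $u$. By (2.1), the conjugate of the inner sum is a unimodular multiple of
$$\sum_n\beta(gdn)\theta'(n)\chi_n(gd)^2\,\overline{\chi_n(ed^2)}\,\chi_n(u)=\sum_n\beta(gdn)\theta'(n)\chi_n(u'),\qquad u'=ug^2/e,$$
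for a twist $\theta'$. The element $u'$ is integral and has norm $O(N^2/K)$. It arises from $\lessapprox1$ triples $(u,g,e)$. The coefficient of $\Psi(u')^2$ is at most $K/(Nq_d)$, and $\sum_dq_d^{-1}\lessapprox1$. ∎

**Proposition 3.3.** *Let $c(n)\lessapprox N^{-1/2}$ be supported on $q_n\asymp N$, and let $a_p\ll P^{-1/2}$ be supported on primes with $q_p\asymp P$. Put*
$$\Phi(u)=\sup\ q_m^{1/2}\Big|\sum_{(n,\mathfrak r)=1}\mu^2(n)c(mn)\theta(n)\chi_n(u)\Big|,$$
*the supremum being over twists $\theta$ and ideals $m\mid\mathfrak r$ with $q_{\mathfrak r}\le ZNP$. Then*
$$\sum_{q_u\le K}\Big|\sum_nc(n)\chi_n(u)\Big|^2\Big|\sum_pa_p\chi_p(u)\Big|^2\lessapprox K+NP^5+\sum_{q_u\ll K}\Phi(u)^2+P^5\sum_{q_u\ll K/P^6}\Phi(u)^2 .$$

*Proof.* Write each index uniquely as $bn$, with $b$ powerful, $n$ squarefree and $(b,n)=1$. The sequence $q_b^{1/2}c(bn)\mu^2(n)1_{(n,b)=1}$ satisfies the hypotheses with length $N/q_b$, and its function $\Phi$ is at most the original one. Since $\sum_bq_b^{-1/2}\lessapprox1$, Minkowski's inequality lets us assume that $c$ has squarefree support.

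In the product of the two sums, the terms with $p\mid n$ contribute $O(\sum_pP^{-1}\Phi(u))=O(\Phi(u))$, which is acceptable. The other terms have coefficients
$$\alpha(n)=\mu^2(n)\sum_{p\mid n}a_pc(n/p),$$
of length $NP$, with $\|\alpha\|\lessapprox1$. Apply Lemma 3.1. Fix $g,d,e,\theta$ and put $m=gd$, which we may take squarefree. The range of $v$ and the prefactor are
$$q_v\le K_1\asymp\frac{N^2P^2q_e}{Kq_g^2},\qquad \frac{Kq_g}{NPq_e}\asymp\frac{NP}{q_gK_1}.$$
Split $\alpha(mn)$ according as $p\mid m$ or $p\mid n$.

*Terms with $p\mid m$.* Use Lemma 3.2 with
$$\beta(n)=1_{(n,m)=1}\,\theta(n)\chi_n(ed^2)\sum_{p\mid m}a_pc(mn/p).$$
The length is $NP/q_m$, and $\|\beta\|^2\lessapprox q_m^{-1}$. We may take $\Psi(u)=Z^{o(1)}q_m^{-1/2}\Phi(ued^2)$. After multiplication by the prefactor, the contribution is
$$\lessapprox\frac{NP}{q_gq_m}+\frac1{q_g}\sum_{q_u\ll K,\ ed^2\mid u}\Phi(u)^2.\tag{3.1}$$

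*Terms with $p\mid n$.* Replace $n$ by $pn$, and split the primes into $O(1)$ sets on which $\nu=\mathcal R(\cdot,p)$ is constant. We have
$$\chi_n(p)^2\,\overline{\chi_n(v)}=\overline{\chi_n(vp^4)},$$
and both sides vanish if $p\mid n$. By (2.1), the inner sum therefore equals $\sum_pa'_{p,v}G(vp^4)$, where $|a'_{p,v}|\le|a_p|$ and
$$G(v)=\sum_n\beta(n)\gamma(n)\overline{\chi_n(v)},\qquad\beta(n)=c(mn)\,\nu\theta(n)\chi_n(ed^2).$$
By Cauchy–Schwarz and the divisor bound, its square summed over $v$ is
$$\ll\sum_{q_v\le K_1}\sum_{q_p\asymp P}|G(vp^4)|^2\lessapprox\sum_{q_v\ll K_1P^4}|G(v)|^2 .$$
Apply Lemma 3.2 with length $N/q_m$, and with the same bounds for $\|\beta\|$ and $\Psi$ as before. The new range is
$$\frac{(N/q_m)^2}{K_1P^4}\asymp \frac{K}{P^6q_eq_d^2}.$$
After multiplication by the prefactor, the contribution is
$$\lessapprox\frac{NP^5}{q_gq_m}+\frac{P^5}{q_g}\sum_{q_u\ll K/P^6,\ ed^2\mid u}\Phi(u)^2.\tag{3.2}$$
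Summing (3.1) and (3.2) over $g$, $d$ and $e\mid g$ with the divisor bound completes the proof. ∎

## 4. The mixed moment

**Theorem 2.** *Fix an integer $k\ge0$. Let $P\ge1$ and $X\ge P^k$, and put $D_k(K)=P^k(X^2/K)^{7/18}$. Then*
$$\mathcal I_k(K):=\sum_{q_u\le K,\ u\text{ regular}}\mathsf L(u)^2\,\mathsf S(u;X)^2\,\mathsf Q(u)^{2k}\lessapprox P^5K\max\{1,D_k(K)\}^{3/4}.$$

Taking $P$ to be a small power of $K$ gives (1.1).

We first bound $\Phi$ for the products that occur. For $k\ge1$ and frozen twists and weights, write
$$A_{X_1,X_2}(u)=S(\theta_1\psi_u;X_1)S(\theta_2\psi_u;X_2)\prod_{i=3}^{k+1}Q(\theta_i\psi_u;P)=\sum_nc(n)\chi_n(u).$$
These coefficients satisfy the hypotheses of Proposition 3.3 with $N=X_1X_2P^{k-1}$.

**Lemma 4.1.** *For these coefficients and every $u$,*
$$\Phi(u)\lessapprox\mathsf Q(u)^{k-1}\sup_{\theta,b_1,b_2}\big|S(\theta\theta_1\psi_u;X_1/q_{b_1})\,S(\theta\theta_2\psi_u;X_2/q_{b_2})\big|.$$
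*If $Y_1Y_2=X_1X_2$ and $|\omega|=1$, the same holds for $A_{X_1,X_2}-\omega A_{Y_1,Y_2}$, with the corresponding difference of products inside the absolute value.*

*Proof.* Since $(m,n)=1$, a factorization of $mn$ into $k+1$ factors is a pair of factorizations $m=\prod m_i$ and $n=\prod n_i$. Write
$$\mu^2(n)1_{(n,\mathfrak r)=1}=\sum_{d_i\mid n_i}\kappa(d_1,\dots,d_{k+1}).$$
Here $\kappa$ is multiplicative. Its local generating polynomial is $\prod(1-x_i)$ at $p\mid\mathfrak r$, and $(1+\sum x_i)\prod(1-x_i)$ at other primes. The latter has no linear terms, so
$$\sum_{q_{d_i}\le Z^{O(1)}}|\kappa(d_1,\dots,d_{k+1})|\prod_i q_{d_i}^{-1/2}\lessapprox1.$$

For fixed $m_i,d_i$, the remaining variables separate. Put $b_i=m_id_i$. The factors with $i\le2$ become $q_{b_i}^{-1/2}S(\theta\theta_i\psi_u;X_i/q_{b_i})$. A prime factor is a sum $Q$ if $b_i=1$, is $O(q_{b_i}^{-1/2})$ if $b_i$ is prime, and vanishes otherwise. This proves the first claim.

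The coefficients of this expansion do not depend on $X_1,X_2$, which proves the second. ∎

*Proof of Theorem 2.* We induct on $k$ and may assume $K\ge1$. Lemma 2.1(c) and (Q2) give $\mathcal I_0(K)\lessapprox K$. Let $k\ge1$ and $D=D_k(K)$.

If $D\ge P$, Lemma 2.1(a) gives $\mathcal I_k(K)\lessapprox P^{3/4}\mathcal I_{k-1}(K)$. This suffices because $D_{k-1}(K)=D/P\ge1$.

Now suppose $D<P$, and put $R=P^{k-1}$. Then $X^2R^{18/7}<K$. Since $X\ge R$, we obtain
$$XR\le K^{1/2},\qquad R\le K^{1/4}.$$
We have $\mathsf Q^{2k}\ll1+\sup|Q|^{2k}$, and the term $1$ gives $\mathcal I_0(K)$. By Lemma 2.1(c) and freezing, it remains to bound
$$\mathcal J(A)=\sum_{q_u\le K,\ u\text{ regular}}|A(u)\,Q(\theta_0\psi_u;P)|^2$$
for $A=A_{X_1,X_2}$ with $X_1\lessapprox K^{1/2}$ and $X_2\lessapprox X$. Its length is $N=X_1X_2R\lessapprox K$.

Consider any $A$ of length $\lessapprox K$ whose function $\Phi$ satisfies, for $q_u\ll K$,
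$$\Phi(u)\lessapprox\mathsf L(u)\mathsf S(u;X)\mathsf Q(u)^{k-1}\quad(u\text{ regular}),\qquad\Phi(u)^2\lessapprox K^{5/6}\quad(u\text{ exceptional}).\tag{4.1}$$
The exceptional $u$ contribute $\lessapprox P^4K$ to the right side of Proposition 3.3. Hence, for a constant $C$,
$$\mathcal J(A)\lessapprox P^5K+\mathcal I_{k-1}(CK)+P^5\,\mathcal I_{k-1}(CK/P^6).$$
Since $D_{k-1}(K/P^6)=DP^{4/3}$, the induction hypothesis bounds the last term by
$$Z^{o(1)}P^4K\max\{1,DP^{4/3}\}^{3/4}\lessapprox P^5K\max\{1,D\}^{3/4}.$$
The other two terms obey the same bound. So (4.1) implies the required estimate for $\mathcal J(A)$.

*Case 1: $N\lessapprox K^{5/6}$.* The first part of (4.1) follows from Lemmas 4.1 and 2.1(c). The second follows from the trivial bound $\Phi^2\lessapprox N$.

*Case 2: $N>K^{5/6}$.* Put $Y_1=K^{5/6}/R$ and $Y_2=N/K^{5/6}$, so that $Y_1Y_2=X_1X_2$. Since $Y_1\ge K^{7/12}$,
$$X_1,X_2,Y_2\lessapprox Y_1,\qquad Y_2\lessapprox\min\{X,K^{1/6}\}.$$
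Let $t_i$ be the height of $\theta_i$, and put $\omega=(X_1/Y_1)^{it_1}(X_2/Y_2)^{it_2}$. We claim that $A_{X_1,X_2}-\omega A_{Y_1,Y_2}$ satisfies (4.1). The first part follows as in Case 1.

Let $u$ be exceptional, and let $\theta$ have height $t$. The conductors are bounded, so moving the Mellin integral to $\operatorname{Re}s=\frac12$ gives, for every $X'>0$,
$$S(\theta\theta_i\psi_u;X')=\rho_i\,X'^{\,1/2+it+it_i}+O(Z^{o(1)}),$$
where $\rho_i\ll1$ does not depend on $X'$. In the difference of products in Lemma 4.1, the products of main terms cancel exactly, by the choice of $\omega$ and because $Y_1Y_2=X_1X_2$. What remains is $\lessapprox Y_1^{1/2}$. Since $\mathsf Q^2\ll P$ trivially, $\Phi(u)^2\lessapprox Y_1R=K^{5/6}$. This proves the claim.

It remains to bound $\mathcal J(A_{Y_1,Y_2})$. By Lemma 2.1(b) and freezing, we may replace $Y_1$ by a length $Y_1'\lessapprox K/Y_1=K^{1/6}R$. The total length becomes
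$$Y_1'Y_2R\lessapprox K^{1/3}R^2\le K^{5/6},$$
so Case 1 applies. ∎

## 5. Characters with a zero far to the right

Put $\ell=5/29$, fix a large even integer $k$, and let $P=Z^{\ell/k}$. In this section $u$ is sixth-power-free and prime to $\mathcal S$, with $q_u\asymp U$ and $Z^{1/10}\le U\le Z^{5\ell}$. Such $u$ are regular, and
$$P\le U^{2/k},\qquad U^{1/5}\le P^k.$$

Choose $T_0=Z^{o(1)}$ beyond which the kernels used below have negligible tails. Form $\mathsf Q_1,\dots,\mathsf Q_k$ with height $T_0$ and with weights supported in disjoint subintervals of $(1,2)$. Form $\mathsf L,\mathsf S,\mathsf M$ with height $4T_0/\epsilon_Z$ and weight $\Omega$.

The next lemma is the zero detector of [O, §8]. We include a proof in our notation.

**Lemma 5.1.** *To each $u$ one can attach $a=a(u)\in[0.51,7/8]$ with the following properties, where $\delta_u=2a-1$.*

(a) *For $\nu\in\Theta$, we have $1/L(s,\nu\psi_u)\lessapprox1$ when $\operatorname{Re}s\ge a+2\epsilon_Z$ and $|\operatorname{Im}s|\le T_0$. Also $\mathsf Q_i(u)^2\lessapprox P^{\delta_u}$.*

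(b) *Let $a>0.51$ and $1\le\tau\le\frac32$. There are $X_1\le U^\tau$ and $X_2\lessapprox U^{1/2}$ with $X_1X_2\gg U^\tau$, chosen from $O(\log^2Z)$ pairs independent of $u$, such that*
$$\mathsf M(u;X_1)^2\gtrapprox X_1^{\delta_u},\qquad\min\{\mathsf S(u;X_2),\mathsf L(u)\}^2\gtrapprox X_2^{\delta_u}.$$

*Proof.* Let $a_j$ be the maximum of $0.51$ and the real parts of the zeros of the functions $L(s,\nu\psi_u)$ with $|\operatorname{Im}s|\le3jT_0$. For some $1\le j\le1/\epsilon_Z$ we have $a_{j+1}\le a_j+\epsilon_Z$. Put $a=a_j$. Then (2.2) holds for $\operatorname{Re}s\ge a+2\epsilon_Z$ and $|\operatorname{Im}s|\le(3j+2)T_0$. This gives (a). Together with Mellin inversion and (2.3), it also gives, for twists of height at most $(3j+1)T_0$,
$$|M(\theta\psi_u;X)|^2\lessapprox X^{\delta_u},\qquad|S(\theta\psi_u;X)|^2\lessapprox\min\{X,U/X\}^{\delta_u}.\tag{5.1}$$

If $a>0.51$, then for some $\psi=\nu\psi_u$ the function $L(s,\psi)$ has a zero $\rho$ with $\operatorname{Re}\rho=a$ and $|\operatorname{Im}\rho|\le3jT_0$. Put $V(x)=\sum_{i\ge0}\Omega(2^ix)$, which is $1$ on $(0,1]$ and $0$ on $[2,\infty)$. Define
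$$\Sigma(Y)=\sum_{l,n}\mu(l)V(q_l/U^\tau)\psi(ln)q_{ln}^{-\rho}V(q_{ln}/Y).$$
Möbius inversion gives $\Sigma(U^\tau/2)=1$. In the Mellin integral for $\Sigma(U^{20})$, the zero cancels the pole of $\widehat V$ at $0$. Moving to real part $-\frac14$ shows that $\Sigma(U^{20})=o(1)$.

Subtract the two sums, split $l,n$ dyadically with $\Omega$, and separate the variables by Mellin inversion. We find $X_1\le U^\tau$ and $X_2$ with $X_1X_2\gg U^\tau$, and a twist of height at most $(3j+1)T_0$, such that
$$|M(\theta\psi_u;X_1)S(\theta\psi_u;X_2)|^2\gtrapprox(X_1X_2)^{\delta_u}.$$
Comparison with (5.1) gives $X_2\lessapprox U^{1/2}$ and the lower bounds for both factors. The lower bound for $\mathsf L$ follows as in Lemma 2.1(c). ∎

A *class* is a set $\mathcal B$ of such $u$, defined along a sequence $Z\to\infty$, for which there are constants $\lambda,\delta,\varphi,y_i$ with
$$\#\mathcal B=U^{1-\lambda+o(1)},\qquad\delta_u=\delta+o(1),\qquad\mathsf L(u)^2=U^{\varphi+o(1)},\qquad\mathsf Q_i(u)^2=P^{y_i+o(1)}$$
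uniformly on $\mathcal B$. Let $y$ be the mean of the $y_i$. Then $\varphi\ge0$ and $0\le y\le\delta\le\frac34$.

**Proposition 5.2.** *Every class satisfies, with an absolute implied constant,*
$$\Lambda:=\lambda-\frac\varphi2\ \ge\ \Lambda_0-O(1/k),\qquad\text{where }\Lambda_0=\frac{87\delta+15y-4}{138}.$$

*Proof.* **Step 1: consequences of the moments.** By (Q2) and Lemma 2.1(c), $\lambda\ge2\varphi$. Hence
$$\Lambda\ge\tfrac34\lambda\ge0.\tag{5.2}$$
If $\delta=\frac1{50}$ then $\Lambda_0<0$, so we may assume $\delta>\frac1{50}$.

Given $\tau\in[1,\frac32]$, apply Lemma 5.1(b). After passing to a subset with the same $\lambda$ and to a subsequence, we have $X_1=U^{r+o(1)}$ and $X_2=U^{m+o(1)}$ for real numbers $r,m$ with
$$r\le\tau,\qquad0\le m\le\tfrac12,\qquad r+m\ge\tau,\qquad\varphi\ge\delta m.$$

For $0\le z\le\frac15$, select the $j=\max\{0,\lfloor z\log U/\log P\rfloor-1\}$ indices with the largest $y_i$. Over these indices, $\prod\mathsf Q_i^2\ge U^{yz-O(1/k)}$. Put $z(m)=\min\{\frac15,\frac7{18}(1-2m)\}$. Up to errors $O(1/k)$, we obtain
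$$\delta-\lambda\le(\tfrac56-\delta)(r-1)\qquad\text{if }r\ge1,\tag{5.3}$$
$$\delta-\lambda\le(\delta-\tfrac y2)(1-r)\qquad\text{if }\tfrac35\le r\le1,\tag{5.4}$$
$$\lambda\ge\varphi+\delta m+y\,z(m).\tag{5.5}$$

These follow from the moments in turn.

- (5.3) is (Q3).
- (5.4) is (Q4) with $z=(1-r)/2$, for which $2r+8z\le\frac{14}5$. If $j=0$, use (Q3) instead.
- (5.5) is Theorem 2 with $j$ prime factors, $z=z(m)$ and $X=U^{\max\{m,1/5\}}$. Here $X\ge P^j$ and $D_j(U)\le1$.

Increase $\lambda$ by $O(1/k)$ so that these inequalities hold exactly. It now suffices to show that $\Lambda\ge\Lambda_0$.

**Step 2: eliminating $r$ and $\tau$.** Put $\xi=\delta-\lambda$. Since $\Lambda_0<\frac34\delta$, (5.2) lets us assume $\xi>0$. Put
$$x=\delta-y\ge0,\qquad A_1=\delta-\tfrac y2,\qquad A_2=\tfrac56-\delta,\qquad\tau_0=1+\xi/A_2.$$
The choice $\tau=\frac32$ forces $r\ge1$, so (5.3) gives $\tau_0\le\frac32$. For $1\le\tau<\tau_0$, (5.3) excludes $r\ge1$. Letting $\tau\uparrow\tau_0$, compactness gives $r\le1$ and $m\in[0,\frac12]$ with $r+m\ge\tau_0$, $\varphi\ge\delta m$ and (5.5).

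We also have $\xi\le A_1(1-r)$ for each $\tau<\tau_0$, and hence in the limit. For $r\ge\frac35$ this is (5.4). For $r<\frac35$ we have $m>\frac25$, and (5.5) gives $\xi\le\delta(1-2m)\le\delta/5\le A_1(1-r)$. Therefore
$$m\ge\xi\,(1/A_1+1/A_2).$$

By Cauchy–Schwarz, $1/A_1+1/A_2$ is at least each of $(1+\sqrt2)^2/(2A_1+A_2)$ and $9/(A_1+4A_2)$. We have $2A_1+A_2=\frac56+x$, and $A_1+4A_2\le1+\frac x2$ when $\delta\ge\frac23$. Since $345(3-2\sqrt2)<59.2$, this yields
$$414\xi\le(59.2+72x)m\quad\text{always},\qquad414\xi\le(46+23x)m\quad\text{if }\delta\ge\tfrac23.\tag{5.6}$$

**Step 3: the numerical inequality.** From (5.5) and $\varphi\ge\delta m$,
$$2\Lambda\ge\lambda+\delta m+yz(m),\qquad\Lambda\ge\tfrac32\delta m+yz(m).$$
Put $E=414(\Lambda-\Lambda_0)$. We have $414\Lambda_0=306\delta-45x-12$, and $414z(m)=161-322m$ for $m\ge\frac14$. So (5.2) and the last two inequalities become
$$E\ge4.5\delta+12+45x-\tfrac34\cdot414\xi,\tag{5.7}$$
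$$2E\ge(92m-37)\delta+24+(322m-71)x-414\xi\qquad(m\ge\tfrac14),\tag{5.8}$$
$$E\ge12-(145-299m)\delta+(322m-116)x\qquad(m\ge\tfrac14).\tag{5.9}$$
Insert (5.6). In every case below the resulting coefficient of $x$ is positive, so we drop that term.

First suppose $\frac23\le\delta\le\frac34$.

- If $m\le\frac{10}{23}$, then (5.7) gives $E\ge15-34.5m\ge0$.
- If $m\ge\frac{10}{23}$, then (5.9) gives $E\ge12-15\delta>0$.

Now suppose $\delta\le\frac23$.

- If $m\le\frac14$, then (5.7) gives $E\ge12-44.4m>0$.
- If $\frac14\le m\le\frac13$, adding (5.7) and (5.8) gives
$$3E\ge(92m-32.5)\delta+36-103.6m\ge\tfrac13(43-126.8m)>0.$$
- If $\frac13\le m\le\frac{37}{92}$, then (5.8) gives
$$2E\ge\tfrac23(92m-37)+24-59.2m=\tfrac13(6.4m-2)>0.$$
- If $m\ge\frac{37}{92}$ and $E<0$, then (5.9) and (5.8) give $(145-299m)\delta>12$ and $(92m-37)\delta<59.2m-24$. Hence $12(92m-37)<(59.2m-24)(145-299m)$, that is,
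$$17700.8\,m^2-14656\,m+3036<0.$$
This is impossible, because $7328^2=53\,699\,584<53\,737\,200=17700\cdot3036$.

Thus $E\ge0$ in all cases. ∎

## 6. Proof of Theorem 1

### The cubic theta average

We quote the construction of [O]. The bound (6.1) is [L1, Proposition 16.2] and also [XS, Proposition 3.1]. The identity (6.2) is [L1, (4.9) and (8.2)]. The local factors are those of [O, Lemma 7.1], written out in the proof of [L1, Lemma 17.1].

**(Q5)** Suppose that
$$l_x+l_y+\ell=1,\qquad b=l_y-l_x>0,\qquad\tfrac16\le\ell<\tfrac15,\qquad l_x>\ell,\qquad l_y-\ell>11b/6.$$
Let $k$ be even and $P=Z^{\ell/k}$. Let $W_1,\dots,W_k\ge0$ be nonzero weights supported in disjoint subintervals of $(1,2)$. Let $\mathcal S$ contain all primes up to a sufficiently large norm. Then there is a quantity $I_\eta(Z)$ with
$$I_\eta(Z)\lessapprox Z^{l_x/2+b/12}\tag{6.1}$$
and
$$I_\eta(Z)=\sum_u{}^{(6)}\frac{\omega_u}{(2\pi i)^3}\int_{(3)}\int_{(3)}\int_{(2)}Z^{l_x(\frac12-z)+s+z-1+l_y(w-1)}\,\mathcal K\,\frac{L(6z,1)L(w,\psi_u)}{q_u^{z}\,L(s,\eta\bar\psi_u)}\,\mathfrak H_u\,dz\,dw\,ds.\tag{6.2}$$

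Here $|\omega_u|=1$ and $\omega_1=1$, and $\psi_u$ is principal only for $u=1$. The kernel is $\mathcal K=e^{(s+z-1)^2}\mathcal M(z)\widehat W(w)$. The function $\mathcal M$ is holomorphic for $\operatorname{Re}z>0$ and $\widehat W$ is entire. Both decay rapidly in vertical strips, and $\mathcal M(\frac16)\widehat W(1)>0$. Further,
$$\mathfrak H_u=\sum_{p_1,\dots,p_k}\ \prod_iW_i(q_{p_i}/P)q_{p_i}^{z-1}G_{p_i}\prod_{p\ne p_1,\dots,p_k}H_p,$$
where the $p_i$ lie in the identity class of $\mathcal T$.

Put $q=q_p$, $\mathsf v=q^{-6z}$, $\mathsf w=\chi_p(u)q^{-w}$ and $\mathsf d=\eta(p)\overline{\chi_p(u)}q^{-s}$. Then
$$H_p=\frac{1-\mathsf{vw}+(1-\mathsf v)(1-\mathsf w)\eta(p)q^{-s}\Pi_p}{1-\mathsf d},\qquad G_p=\frac{(1-\mathsf v)(1-\mathsf w)}{1-\mathsf d}\Pi_p-q^{-w}H_p,$$
where $\Pi_p=\overline{\eta(p)}q^sP_p^*$ in the notation of [L1]. The explicit formula for $P_p^*$ has only the denominators $1-\mathsf v$ and $1-c_pq^{4-6s-6z}$, with $|c_p|=1$. Wherever these are bounded away from zero and $\operatorname{Re}s,\operatorname{Re}w\ge0$, it gives
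$$\Pi_p=-\overline{\chi_p(u)}+O\big(|q^{4-5s-6z}|+|q^{1-w-6z}|\big)\qquad(p\nmid u).$$
For $p\mid u$ it gives $\Pi_p\ll\max|q^\alpha|$, the maximum being over
$$\alpha\in\{4-5s-6z,\ 1-w,\ \tfrac32-2s,\ 2-2s-w,\ 2-3s,\ \tfrac52-3s-w,\ 3-5s\}.$$

### Parameters

Take
$$l_x=\tfrac{11}{29},\qquad l_y=\tfrac{13}{29},\qquad\ell=\tfrac5{29},\qquad b=\tfrac2{29},\qquad h=1-l_x+\ell=\tfrac{23}{29}.$$
These satisfy the hypotheses of (Q5). Put $C(s)=s-\frac56+\frac{l_x}3+\frac\ell6=s-\frac{59}{87}$. Then
$$\frac{l_x}2+\frac b{12}=\frac{17}{87}=C\Big(\frac{76}{87}\Big).$$
Suppose, for a contradiction, that $\Delta=\beta_*-\frac{76}{87}>0$.

### The terms $u\ne1$

Put $z_0=0.34$. In the region $\operatorname{Re}s\ge0.51$, $\operatorname{Re}w\ge\frac12$, $\operatorname{Re}z\ge z_0$, the local factors are holomorphic, and the formulas above give
$$H_p=1+O(q^{-1.01}),\qquad G_p=-\overline{\chi_p(u)}+O(q^{-1/2})\qquad(p\nmid u),$$
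$$H_p=1+O(q^{-0.01}),\qquad G_p\ll q^{1/2}\qquad(p\mid u).$$
Thus $\prod_pH_p\ll q_u^\varepsilon$, and for large $Z$,
$$\mathfrak H_u=\prod_pH_p\cdot\prod_{i\le k}\sum_{p_i}W_i(q_{p_i}/P)q_{p_i}^{z-1}\frac{G_{p_i}}{H_{p_i}}.\tag{6.3}$$
When the prime sums are bounded trivially, the powers depending on $\operatorname{Re}z$ in (6.2) combine to $(Z^h/q_u)^{\operatorname{Re}z}$. Moving $z$ far to the right, we may therefore assume $q_u\le Z^{h+o(1)}$.

Form $\mathsf Q_i$ with the weight $W_i(x)x^{z_0-1}$. For $\operatorname{Re}z=z_0$ and $|\operatorname{Im}z|\le T_0$, the $i$th sum in (6.3) is $O(P^{z_0-1/2}\mathsf Q_i(u))$. Indeed, characters of $\mathcal T$ detect the ray class. The errors $O(q^{-1/2})$ and the $O(1)$ primes dividing $u$ contribute $O(P^{z_0-1/2})$.

Move $w$ to $\operatorname{Re}w=\frac12$ and $z$ to $\operatorname{Re}z=z_0$, and truncate all heights at $T_0$. Then move $s$ to $\operatorname{Re}s=a(u)+2\epsilon_Z$, using Lemma 5.1(a). For $q_u\le Z^{1/10}$ take $a(u)=\frac78$ and use (Q1). No pole is crossed, and the horizontal segments are negligible. The term indexed by $u$ is therefore
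$$\lessapprox Z^{-18/29+\delta_u/2}\,(Z^h/q_u)^{z_0}\,\mathsf L(u)\prod_{i\le k}\mathsf Q_i(u).\tag{6.4}$$

For $q_u\le Z^{1/10}$, use $\mathsf Q_i\ll P^{1/2}$ and $\sum^{(6)}_{q_u\asymp U}\mathsf L(u)\lessapprox U$. The latter follows from (Q2) and Lemma 2.1(c), since units have $\mathsf L(u)\lessapprox1$. These terms have total exponent at most
$$-\frac{18}{29}+\frac38+\frac\ell2+z_0h+\frac{1-z_0}{10}<0.18<\frac{17}{87}.$$

Divide the remaining $u$ into $Z^{o(1)}$ sets on which each of $q_u$, $Z^{\delta_u}$, $\mathsf L(u)$ and $\mathsf Q_i(u)$ varies by a factor of at most $2$. Along a subsequence of any sequence $Z\to\infty$, the set with the largest contribution is a class, with $U=Z^{d+o(1)}$ and $\frac1{10}\le d\le h<5\ell$. By (6.4), its exponent is at most
$$-\frac{18}{29}+\frac\delta2+\frac{\ell y}2+z_0(h-d)+d(1-\Lambda)=\frac{17}{87}+d(\Lambda_0-\Lambda)-(h-d)(1-z_0-\Lambda_0).$$
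Since $\Lambda_0<0.53<1-z_0$, Proposition 5.2 shows that the terms $u\ne1$ together contribute
$$\lessapprox Z^{17/87+c_0/k},\tag{6.5}$$
where $c_0$ is absolute. Fix an even $k$ with $c_0/k<\Delta/2$. This choice does not depend on $\eta$.

### The term $u=1$

We follow [L1, Proposition 17.2] in a slightly larger region. For $\operatorname{Re}s\ge0.87$, $\operatorname{Re}w\ge0.95$ and $\operatorname{Re}z\ge0.165$, the local formulas give
$$H_p=1+O(q^{-1.81}),\qquad G_p/H_p=-1+O(q^{-0.87}).$$
So $H_\eta(s)=\prod_pH_p(s,1,\frac16)$ is holomorphic for $\operatorname{Re}s>0.87$, and $|H_\eta-1|\le\frac12$ once $\mathcal S$ is large enough.

Move to the real parts $(\beta_*+\varepsilon,1+\varepsilon,\frac16+\varepsilon)$. Then move $w$ to $0.95$, and in the residue at $w=1$ move $z$ to $0.165$. The integrand has exponent at most
$$C(\operatorname{Re}s)+h(\operatorname{Re}z-\tfrac16)+l_y(\operatorname{Re}w-1).$$
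Hence the two shifted integrals are $O(Z^{C(\beta_*)-h/600+3\varepsilon})$.

At the double residue, (6.3) gives
$$\mathfrak H_1=H_\eta(s)Z^{\ell/6}\mathcal A(Z)\big(1+O(P^{-0.87})\big),\qquad\mathcal A(Z)=Z^{-\ell/6}\prod_i\sum_{p_i}W_i(q_{p_i}/P)q_{p_i}^{-5/6}.$$
The prime ideal theorem in ray classes gives $\mathcal A(Z)\asymp(\log Z)^{-k}$. Bound the error term on $\operatorname{Re}s=\beta_*+\varepsilon$, and move the main term to $\operatorname{Re}s=2$. The term $u=1$ then equals
$$c_{\mathcal S}\mathcal A(Z)f_\eta(Z)+O\big(Z^{C(\beta_*)-\sigma_1+3\varepsilon}\big),\qquad\sigma_1=\min\{h/600,\ 0.87\ell/k\},\tag{6.6}$$
where $c_{\mathcal S}>0$ and
$$f_\eta(Z)=\frac1{2\pi i}\int_{(2)}Z^{C(s)}e^{(s-5/6)^2}\frac{H_\eta(s)}{L(s,\eta)}\,ds.$$

### Conclusion

We have $C(\beta_*)=\frac{17}{87}+\Delta$. So (6.1), (6.5) and (6.6) give
$$f_\eta(Z)\ll_\eta Z^{C(\beta_*)-\sigma}\quad(Z\ge1),\qquad\sigma=\tfrac12\min\{\Delta/2,\sigma_1\}>0,$$
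and $\sigma$ does not depend on $\eta$.

We finish as in [O, Proposition 2.1]. Moving the contour to the right shows that $f_\eta(Z)$ decays faster than any power as $Z\to0$. Therefore
$$\int_0^\infty f_\eta(Z)Z^{-C(s)}\,\frac{dZ}Z$$
is holomorphic for $\operatorname{Re}s>\beta_*-\sigma$. By Mellin inversion it equals $e^{(s-5/6)^2}H_\eta(s)/L(s,\eta)$. Since $H_\eta$ does not vanish there, $L(s,\eta)$ has no zero in this half-plane. The same holds after restoring the Euler factors at $\mathcal S$. As $\eta$ was arbitrary, this contradicts the definition of $\beta_*$. Hence $\beta_*\le76/87$.

Finally, let $\chi$ be a Dirichlet character. The Hecke $L$-function of $\chi\circ\mathrm N_{F/\mathbb Q}$ is the product of the Dirichlet $L$-functions of $\chi$ and $\chi\chi_{-3}$, up to finitely many Euler factors that do not vanish for $\operatorname{Re}s>0$. Both factors are holomorphic away from $s=1$, and nonvanishing at $s=1$ is classical. This proves the Dirichlet assertion. ∎
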